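\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}

\title[Hirschowitz's conjecture on the formal principle]{Fedosov recursions and Hirschowitz's conjecture \\ on the formal principle}
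\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hirschowitz conjectured that an unobstructed compact complex submanifold with globally generated normal bundle satisfies the formal principle.
We show that this is false, already for a rational curve in a threefold, and we determine the globally generated normal bundles of rational curves for which it can fail.
We then prove the formal principle for all deformations of any such submanifold outside an explicit proper analytic subset of the Douady space.
In particular, it holds for the zero section of every globally generated vector bundle on a compact complex manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The formal principle asks whether the formal neighborhood $\hat X$ of a compact complex submanifold $A\subset X$ determines the germ $(X,A)$.
One says that $A\subset X$ \emph{satisfies the formal principle} if, for every isomorphism $\phi$ from $\hat X$ to the formal neighborhood of a compact submanifold $A'\subset X'$ and for every $k$, some biholomorphism $(X,A)\to(X',A')$ agrees with $\phi$ to order $k$ along $A$.
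This is known for negative normal bundles by work of Grauert \cite{Gra}, and under various positivity assumptions by work of Griffiths \cite{Gri}, Commichau--Grauert \cite{CG}, Hirschowitz \cite{Hir} and Steinbiss \cite{Ste}.
Arnold \cite{Arn} found that it fails for certain elliptic curves that do not move in the ambient surface.

Let us call $A$ \emph{free} if its normal bundle $N$ is globally generated and $A$ is unobstructed, i.e.\ the Douady space of $X$ is smooth at $[A]$.
Hirschowitz \cite{Hir} conjectured in 1981 that every free submanifold satisfies the formal principle.
We follow the formulation of Hwang \cite{Hwa}, who singles out two cases: free rational curves, and zero sections of globally generated vector bundles.
Hwang proved the formal principle for a sufficiently general deformation of $A$ when the sections of $N$ separate the points of $A$, and for a sufficiently general free rational curve.
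He also proved the vector bundle case when $A$ is Fano or the sections separate points.
To our knowledge, the conjecture has remained open in both cases.

This paper settles the conjecture and its two special cases.
The first theorem gives a negative answer for rational curves.

\begin{theorem}
\label{thm:first}
Let $N$ be a globally generated vector bundle on $\PP^1$ that is neither ample nor trivial.
There are complex manifolds $X_0$ and $X_1$, each containing $A=\PP^1$ as a free submanifold with normal bundle $N$, such that $\hat X_0$ and $\hat X_1$ are isomorphic but the germs $(X_0,A)$ and $(X_1,A)$ are not.
\end{theorem}

\begin{example}
For $N=\cO(1)\oplus\cO$, glue two copies of $\CC^4$ by
\[ (z,w,u,y)\longmapsto (1/z,\ w/z,\ u+w^2/z,\ y). \]
The threefold $X_\eps$, $\eps\in\{0,1\}$, is the local orbit space of the vector field
\[ y^2\partial_y+\tfrac12 w\partial_w+(u-\eps y)\partial_u \]
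near the curve $\{w=0,\ u=1,\ y=0\}$.
\end{example}

The second theorem locates the members of a family at which such a failure can occur.
For a free submanifold $A$, let $K$ be a small neighborhood of $0=[A]$ in the Douady space, and let
\[ K\xleftarrow{\ p\ }U\xrightarrow{\ \mu\ }X \]
be the universal family, with members $A_t=\mu(p^{-1}(t))$.
The \emph{defect} $c(t)$ is the codimension in $T_qU$, for any $q\in p^{-1}(t)$, of the span of all iterated Lie brackets of vector fields tangent to the fibers of $p$ or of $\mu$.
It does not depend on $q$, and it is constant outside a proper analytic subset of $K$ (Lemma~\ref{lem:defect}).

\begin{theorem}
\label{thm:second}
Let $A\subset X$ be a free submanifold, and let $\phi:\hat X\to Y$ be a formal map to a complex manifold.
\begin{enumerate}
\item If $c(0)=0$, then $\phi$ converges.
\item If $c$ is constant near $0$, then for every $k$ there is a holomorphic map $(X,A)\to Y$ that agrees with $\phi$ to order $k$ along $A$.
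\end{enumerate}
In both cases $A\subset X$ satisfies the formal principle.
\end{theorem}

\begin{corollary}
\label{cor:main}
\begin{enumerate}
\item If $A\subset X$ is free, then $A_t\subset X$ satisfies the formal principle for all $t$ outside a proper analytic subset of $K$.
\item The zero section of any globally generated vector bundle on any compact complex manifold satisfies the formal principle.
\item A free submanifold satisfies the formal principle if $H^0(A,N^\vee)=0$ or if $N$ is trivial. In particular, every free hypersurface does.
\item Let $N$ be a globally generated bundle on $\PP^1$. The formal principle holds for all embeddings of $\PP^1$ with normal bundle $N$ if and only if $N$ is ample or trivial.
\end{enumerate}
\end{corollary}

The first two items remove the separation and Fano hypotheses from Hwang's theorems.
The third overlaps with the classical results quoted above, and it shows that our counterexample has the least possible dimension and codimension.
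Hong and Hwang \cite{HH} conjectured that formal isomorphisms converge along a general member of a bracket-generating family of rational curves, and proved this for families of Goursat type.
Theorem~\ref{thm:second}(1) gives convergence for submanifolds of any dimension, at every member where the brackets on the universal family span.

Part of our method resembles the work of Batakidis--Voglaire \cite{BV} on Lie pairs (see also Sti\'enon--Xu \cite{SX}).
There, a transverse geometry is presented by the flat sections of a differential on a larger space.
Equations are then solved by Fedosov's recursion \cite{Fed}, which inverts the lowest order term by a homotopy and treats the other terms as a perturbation raising the degree.
A recursion of the same form appears in both of our proofs.
In Theorem~\ref{thm:first} the perturbation is a differential operator, and the recursion produces Euler's divergent series.
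In Theorem~\ref{thm:second} the compactness of $A$ lets us reduce to a perturbation without derivatives, and the recursion converges.

Three ideas are borrowed.
Propagating convergence along deformations of $A$ goes back to Hirschowitz \cite{Hir}.
Our chains, their doubling, and the use of Artin approximation in the transverse variables are adapted from the Segre set technique in CR geometry, due to Baouendi--Ebenfelt--Rothschild \cite{BER} and Baouendi--Rothschild--Zaitsev \cite{BRZ}.
Irregular singularities were used by Kossovskiy--Shafikov \cite{KS} to produce divergent CR equivalences.

Section~\ref{sec:prelim} collects the tools and defines the defect.
Section~\ref{sec:divergence} contains the proof of Theorem~\ref{thm:first}, and Section~\ref{sec:convergence} those of Theorem~\ref{thm:second} and Corollary~\ref{cor:main}.

\section{Preliminaries}
\label{sec:prelim}

Manifolds are complex unless stated otherwise, and $A$ is always compact and connected.

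\subsection{Formal maps and flat sections}

Let $A^{(k)}\subset X$ be the $k$-th infinitesimal neighborhood of $A$.
A \emph{formal map} $\phi:\hat X\to Y$ is a compatible system of holomorphic maps $A^{(k)}\to Y$.
Two maps \emph{agree to order $k$} if they coincide on $A^{(k)}$, and $\phi$ \emph{converges} if it is induced by a holomorphic map defined near $A$.
In local coordinates, $\phi$ is a power series in the normal variables with coefficients holomorphic on $A$.
It can be differentiated, so it has prolongations $j^k\phi:\hat X\to J^k(X,Y)$, which are formal maps to the manifolds of $k$-jets.

Suppose that $A$ also lies in a manifold $Z$, and that $\varpi:(Z,A)\to(X,A)$ is a germ of submersion equal to the identity on $A$.
Then $(T_Z,\ker d\varpi)$ is a Lie pair.
We call a holomorphic or formal map on $Z$ \emph{flat} if its differential vanishes on $\ker d\varpi$.

\begin{lemma}
\label{lem:flat}
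Pullback by $\varpi$ is a bijection from holomorphic maps $(X,A)\to Y$ onto flat holomorphic maps $(Z,A)\to Y$, and likewise for formal maps.
Two maps agree to order $k$ if and only if their pullbacks do.
Moreover, $\cO_{\hat X}$ is the sheaf of flat sections of $\cO_{\hat Z}$.
\end{lemma}

\begin{proof}
Near a point of $A$ there are coordinates $(x,s)$ on $Z$ with $\varpi(x,s)=x$ and $A\subset\{s=0\}$.
A convergent or formal series is flat exactly when it does not involve $s$.
So locally the inverse of the pullback is the restriction to $\{s=0\}$, and both operations respect the powers of the ideal of $A$.
The local inverses agree by uniqueness, and compatible germs along the compact set $A$ define a map on a neighborhood of $A$.
\end{proof}

\subsection{Fedosov's recursion}

The first half of the next lemma is the mechanism called the Fedosov trick in \cite{BV}.
Let $\m$ be the maximal ideal of a formal power series ring over $\CC$.

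\begin{lemma}
\label{lem:trick}
Let $\delta:W\to W'$ be an injective linear map of finite-dimensional spaces, with left inverse $\kappa$.
Let $Q:\m\otimes W\to\m\otimes W'$ be a map such that $h\equiv h'$ modulo $\m^n$ implies $Q(h)\equiv Q(h')$ modulo $\m^{n+1}$.
For every $g\in\m\otimes W'$, the recursion
\begin{equation}
\label{eq:recursion}
h=\kappa\bigl(g-Q(h)\bigr)
\end{equation}
has a unique solution, and any solution of $\delta h+Q(h)=g$ is equal to it.

If $Q$ is the substitution into a convergent series of order at least two, then this solution is $h=R(g)$, for a convergent series $R$ independent of $g$.
\end{lemma}

\begin{proof}
The right-hand side of \eqref{eq:recursion} is a contraction for the $\m$-adic metric, and applying $\kappa$ to $\delta h+Q(h)=g$ gives \eqref{eq:recursion}.
In the last case, the implicit function theorem gives a holomorphic germ $R:(W',0)\to(W,0)$ with $R(g)=\kappa(g-Q(R(g)))$.
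This identity persists when a formal series is substituted for $g$.
\end{proof}

\subsection{Spaces of maps and approximation}

We will need two classical theorems.

\begin{theorem}[Douady \cite{Dou}, Pourcin \cite{Pou}]
\label{thm:douady}
Let $p:U\to K$ be a proper holomorphic submersion and $Y$ a manifold.
There is a complex space $H$ over $K$ such that, for every complex space $S$ over $K$ (possibly non-reduced), maps $S\to H$ over $K$ correspond naturally to holomorphic maps $S\times_KU\to Y$.
\end{theorem}

Taking for $S$ a double point, one sees that the Zariski tangent space to the fiber of $H\to K$ at a map $g:p^{-1}(t)\to Y$ is $H^0(p^{-1}(t),g^*T_Y)$.

\begin{theorem}[Artin \cite{Art}]
\label{thm:artin}
Let $F(\Lambda,b)=0$ be a finite system of convergent power series equations, with a formal solution $\Lambda(b)$ such that $\Lambda(0)=0$.
For every $k$, it has a convergent solution congruent to $\Lambda(b)$ modulo $(b)^{k+1}$.
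\end{theorem}

The same holds for infinite systems, because the ring $\CC\{\Lambda,b\}$ is Noetherian.

\subsection{Free submanifolds}
\label{ssec:free}

Let $A\subset X$ be free, and identify $A$ with $p^{-1}(0)\subset U$.
We have $T_0K=H^0(A,N)$.
For $a\in A$, the differential $d\mu_a$ induces the evaluation $H^0(A,N)\to N_a$, which is onto.
Hence, if $K$ is a small enough ball, $p$ is a proper submersion with connected fibers, $\mu$ is a submersion, and every $A_t$ is free.

Let $\cL(q)\subset T_qU$ be the span of the values at $q$ of the local sections of $\ker dp$ and $\ker d\mu$ and of all their iterated brackets.
Locally, choose vector fields $\xi_1,\dots,\xi_m$ consisting of a frame of $\ker dp$ and a frame of $\ker d\mu$.
By the Leibniz rule, the $\xi_i$ and their iterated brackets already span $\cL(q)$.

\begin{lemma}
\label{lem:defect}
The subspace $dp(\cL(q))\subset T_tK$ is independent of $q\in p^{-1}(t)$.
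Its codimension $c(t)$ is the codimension of $\cL(q)$, the sets $\{c\geq j\}$ are analytic in $K$, and
\[ c(0)\leq\dim H^0(A,N^\vee). \]
\end{lemma}

\begin{proof}
The first claim follows by Nagano's argument \cite{Nag}.
Let $\xi$ be a constant linear combination of the frame of $\ker dp$, and $\eta$ an iterated bracket of the $\xi_i$.
The vector $(\exp(s\xi)^*\eta)(q)$ is holomorphic in $s$ on a disc independent of $\eta$, and its Taylor coefficients $((\ad\xi)^n\eta)(q)/n!$ lie in $\cL(q)$.
Applying this also to the inverse flow, we see that the flow of $\xi$ preserves $\cL$.
These flows preserve $p$ and fill a neighborhood of $q$ in its fiber, so $dp(\cL(q))$ is constant on each fiber.

The two codimensions agree because $\cL(q)\supset\ker dp$.
Along a local section of $p$, the condition $c\geq j$ is the vanishing of a family of holomorphic minors.

Finally, $dp(\ker d\mu_a)$ is the space of sections of $N$ vanishing at $a$.
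So a linear form on $H^0(A,N)$ that kills $dp(\cL)$ kills the kernel of the surjection $H^0(A,N)\otimes\cO_A\to N$.
It therefore comes from a unique section of $N^\vee$.
\end{proof}

\section{Divergence along rational curves}
\label{sec:divergence}

This section is devoted to Theorem~\ref{thm:first}.
We present $X_0$ and $X_1$ as orbit spaces of two formally conjugate vector fields, and distinguish them by counting holomorphic vector fields.

\subsection{Setup}

Write $N=N_+\oplus\cO^{\oplus d}$ with $N_+=\cO(a_1)\oplus\dots\oplus\cO(a_r)$, where $r,d\geq1$ and $a_i\geq1$.
Let $P\to\PP^1$ be the manifold obtained by gluing two copies of $\CC\times\CC^r\times\CC$ by
\[ z'=1/z,\qquad w_i'=z^{-a_i}w_i,\qquad u'=u+w_1^2/z . \]
The curve $C=\{w=0,\ u=1\}=\{w'=0,\ u'=1\}$ is a copy of $\PP^1$ with normal bundle $N_+\oplus\cO$.
The vector fields
\[ E=\tfrac12\sum_i w_i\partial_{w_i}+u\partial_u,\qquad T=\partial_u \]
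are given by the same formulas in both charts, and $[T,E]=T$.
Let $\g$ be the Lie algebra of germs along $C$ of holomorphic vector fields on $P$.

\begin{lemma}
\label{lem:g}
Every holomorphic function on a connected neighborhood of $C$ is constant.
The Lie algebra $\g$ is finite-dimensional, and $\ad E$ is diagonalizable on it.
\end{lemma}

\begin{proof}
For $\beta\in\CC^r$ and $|z_0|<1$, the formulas
\[ w=\beta\,(z-z_0),\qquad u=1-\beta_1^2\,(z-z_0) \]
define a section of $P\to\PP^1$.
Indeed, in the second chart they read
\[ w_i'=\beta_i\,(z')^{a_i-1}(1-z_0z'),\qquad u'=1-\beta_1^2z_0\,(1-z_0z'). \]
This curve meets $C$ at $z=z_0$ and tends to $C$ as $\beta\to0$.
The map $(z,\beta,z_0)\mapsto(z,w,u)$ is locally invertible where $\beta_1(z-z_0)\neq0$, since $\beta_1=(1-u)/w_1$ and $z-z_0=w_1/\beta_1$.
Hence, in any neighborhood of $C$, these curves cover a nonempty open set.
A holomorphic function is constant on each of them and on $C$, which proves the first claim.

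The bundle $T_P$ has a filtration whose quotients are the pullbacks of $\cO$, of the $\cO(a_i)$, and of $\cO(2)$.
Let $n=\max(2,a_1,\dots,a_r)$.
On any of the above curves, a section of $T_P$ with a zero of order $n+1$ vanishes identically.
So an element of $\g$ that is zero on $C^{(n)}$ is zero, and $\g$ embeds into the finite-dimensional space $H^0(C^{(n)},T_P)$.

The field $2(E-T)$ generates the action $(z,w,u)\mapsto(z,\lambda w,1+\lambda^2(u-1))$ of $\CC^*$.
This action fixes $C$, so it acts on $\g$, and $\ad(E-T)$ is diagonalizable.
So is $\ad E$, because $E=\exp(\ad T)(E-T)$.
\end{proof}

\subsection{Two orbit spaces}

Let $Z=P\times\CC$, with last coordinate $y$, and let $A=C\times\{0\}$.
For $\eps\in\{0,1\}$, set
\[ V_\eps=y^2\partial_y+E-\eps\,yT . \]
Along $A$ we have $V_\eps=\partial_u$, so $V_\eps$ is nowhere tangent to $A$.

Choose a $C^\infty$ submanifold $\Sigma\supset A$ of real codimension two that is transverse to the complex line field spanned by $V_\eps$.
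The map $(s,x)\mapsto\exp(sV_\eps)(x)$ is a diffeomorphism from a neighborhood of $\{0\}\times A$ in $\CC\times\Sigma$ onto a neighborhood of $A$ in $Z$.
The local holomorphic first integrals of $V_\eps$ restrict to a holomorphic atlas on $\Sigma$ near $A$.
We call the resulting manifold $M_\eps$.
The projection along the orbits is a holomorphic submersion
\[ \varpi_\eps:(Z,A)\to(M_\eps,A), \]
equal to the identity on $A$, whose vertical bundle is spanned by $V_\eps$.
The normal bundle of $A$ in $M_\eps$ is the quotient of its normal bundle in $Z$ by $\partial_u$, that is, $N_+\oplus\cO$.

Lemma~\ref{lem:trick}, with $\delta=\kappa=1$ and $Q=-y^2\partial_y$, solves the recursion
\begin{equation}
\label{eq:euler}
f=y+y^2\,\frac{df}{dy}.
\end{equation}
Its solution is Euler's divergent series $f(y)=\sum_{n\geq1}(n-1)!\,y^n$.

\begin{proposition}
\label{prop:formal}
The formal neighborhoods of $A$ in $M_0$ and $M_1$ are isomorphic.
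\end{proposition}

\begin{proof}
The substitutions $u\mapsto u-f(y)$ and $u'\mapsto u'-f(y)$, with all other coordinates fixed, are compatible with the gluing.
Since $f(0)=0$, they define an automorphism $\Phi$ of $\cO_{\hat Z}$ preserving the ideal of $A$.
By \eqref{eq:euler},
\[ V_1(u-f)=u-y-y^2\frac{df}{dy}=u-f . \]
Thus $V_1\circ\Phi=\Phi\circ V_0$ holds on $u$ and likewise on $u'$.
It clearly holds on the other coordinates, hence everywhere.
So $\Phi$ maps $\ker V_0$ onto $\ker V_1$, and we conclude by Lemma~\ref{lem:flat}.
\end{proof}

\subsection{Holomorphic vector fields}

Let $\fa_\eps$ be the space of germs along $A$ of holomorphic vector fields on $M_\eps$, and let $\g_0\subset\g$ be the centralizer of $E$.

\begin{proposition}
\label{prop:fields}
Every germ of holomorphic function on $(M_\eps,A)$ is constant, and
\[ \dim\fa_1<\dim\fa_0=\dim\g_0<\infty . \]
\end{proposition}

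\begin{proof}
A function on $M_\eps$ pulls back to a first integral $F$ of $V_\eps$.
By Lemma~\ref{lem:g}, $F$ depends only on $y$.
Then $y^2\,dF/dy=0$, so $F$ is constant.

Let $\eta\in\fa_\eps$.
Locally, $\eta$ lifts to a holomorphic vector field $\tilde\eta$ on $Z$, which is unique up to a multiple of $V_\eps$.
Hence
\[ \xi=\tilde\eta-\frac{\tilde\eta(y)}{y^2}\,V_\eps \]
is a well-defined meromorphic vector field near $A$.
It kills the function $y$, and $y^2\xi$ is holomorphic.
It determines $\eta$, as it projects to $\eta$ where $y\neq0$.
The bracket $[V_\eps,\xi]$ is a multiple of $V_\eps$ and kills $y$, so it vanishes.
Since $\g$ is finite-dimensional, we may regard $\xi$ as a \emph{convergent} Laurent series in $y$ with coefficients in $\g$, and it satisfies
\begin{equation}
\label{eq:ode}
y^2\frac{d\xi}{dy}+[E-\eps\,yT,\ \xi]=0 .
\end{equation}

Let us first solve \eqref{eq:ode} in formal Laurent series for $\eps=0$.
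On the eigenspace of $\ad E$ with eigenvalue $\lambda$, the equation reads $\lambda\xi+y^2\,d\xi/dy=0$.
If $\lambda\neq0$, the lowest order term shows that $\xi=0$.
If $\lambda=0$, then $\xi$ is constant.
So the formal solutions are the elements of $\g_0$.
Conversely, each element of $\g_0$ is a holomorphic vector field on $(Z,A)$ commuting with $V_0$, and it descends to $M_0$.
Therefore $\fa_0\cong\g_0$.

Now let $\xi$ solve \eqref{eq:ode} for $\eps=1$, and set $\zeta=\exp(f\ad T)\,\xi$.
This is a formal Laurent series with coefficients in $\g$.
Using $\exp(f\ad T)(E-yT)=E+(f-y)T$ and \eqref{eq:euler}, we get
\[ y^2\frac{d\zeta}{dy}=(f-y)[T,\zeta]-[E+(f-y)T,\ \zeta]=-[E,\zeta] . \]
Hence $\zeta\in\g_0$, and $\eta\mapsto\zeta$ is a linear injection $\fa_1\to\g_0$.
The element $E\in\g_0$ is not in its image, because $\exp(-f\ad T)E=E-fT$ diverges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
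Let $X_\eps=M_\eps\times\CC^{d-1}$, and embed $A$ as $A\times\{0\}$.
Its normal bundle is $N$.
Since $H^1(\PP^1,N)=0$, it is unobstructed by Kodaira's theorem \cite{Kod}, hence free.
The two formal neighborhoods are isomorphic by Proposition~\ref{prop:formal}.

Let $t$ denote the coordinates on $\CC^{d-1}$.
Apply Proposition~\ref{prop:fields} for each fixed $t$.
It shows that the ring of holomorphic functions on $(X_\eps,A)$ is $\CC\{t\}$, and that the holomorphic vector fields form a free module over this ring, generated by a basis of $\fa_\eps$ and the $\partial_{t_j}$.
The rank $\dim\fa_\eps+d-1$ of this module is an invariant of the germ $(X_\eps,A)$, and it is different for $\eps=0$ and $\eps=1$.
\end{proof}

\section{Convergence and approximation}
\label{sec:convergence}

We now turn to Theorem~\ref{thm:second}.
The main point is that a formal map depends holomorphically on the variables along the leaves of $\cL$, and depends on the transverse variables only through finitely many formal series.

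\subsection{Setup}

Keep the notation of Section~\ref{ssec:free}, and assume that $c$ is constant near $0$.
By Lemma~\ref{lem:defect}, this includes the case $c(0)=0$.
Fix a formal map $\phi:\hat X\to Y$ and a point $x_0\in A$, which we write $q_0$ when it is seen in $U$.
Let $\hat U$ be the completion of $U$ along $A=p^{-1}(0)$.

Near $q_0$, the spaces $\cL(q)$ form an involutive subbundle of corank $c=c(0)$.
By the Frobenius theorem, it is the vertical bundle of a germ of submersion
\[ b:(U,q_0)\to(\CC^c,0) . \]
Since $\cL$ contains $\ker dp$ and $\ker d\mu$, the map $b$ factors locally through both $p$ and $\mu$.
We may thus choose centered local coordinates
\[ t=(b,\tau)\ \text{ on } K,\qquad (t,v)\ \text{ on } U,\qquad x=(b,z)\ \text{ on } X, \]
in which $p$ and $\mu$ preserve $b$.
We also fix coordinates on the targets of our formal maps, and use the same letter for a formal map and its Taylor series at $x_0$ or $q_0$.
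When series are substituted into a convergent series, the latter is understood to be centered at their constant terms.

\begin{definition}
Let $s$ be any finite set of variables.
A series in $\CC[[b,s]]$ is \emph{tame} if it can be written $\Psi(\Lambda(b),b,s)$, where $\Psi$ is convergent and $\Lambda(b)$ is a finite tuple of formal series in $b$ alone with $\Lambda(0)=0$.
\end{definition}

Convergent series and series in $b$ alone are tame.
Tameness is preserved by substitution into a convergent series, by convergent substitutions $s=s(b,s')$ vanishing at the origin, and by all partial derivatives.
Finitely many tame series can be written with the same $\Lambda$.
If $c=0$, tame means convergent.

\subsection{A reflection identity}
\label{ssec:reflection}

Let $\psi:\hat U\to Y'$ be a formal map to some manifold.
Consider the space $H$ of Theorem~\ref{thm:douady} for the target $Y'$.
We embed its germ at the point $\psi|_A$ into $(\CC^e,0)$, with $e$ the dimension of its Zariski tangent space.
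The projection $H\to K$ and the universal map $H\times_KU\to Y'$ are, locally, restrictions of convergent series $\pr(\theta)$ and $\ev(\theta,v)$, where $\theta\in\CC^e$.

The infinitesimal neighborhoods of $A$ in $U$ are the preimages of those of $0$ in $K$.
So $\psi$ corresponds to a formal section $h(t)$ of $H\to K$, and
\begin{equation}
\label{eq:section}
\pr(h(t))=t,\qquad \ev(h(t),v)=\psi(t,v).
\end{equation}

\begin{proposition}
\label{prop:reflection}
There are an integer $n$ and convergent series $R$ and $\Theta$ such that
\begin{align}
h(t)&=R\bigl(t,v,(\partial_v^\beta\psi(t,v))_{|\beta|\leq n}\bigr), \label{eq:h}\\
\psi(t,v')&=\Theta\bigl(t,v,v',(\partial_v^\beta\psi(t,v))_{|\beta|\leq n}\bigr). \label{eq:reflection}
\end{align}
\end{proposition}

\begin{proof}
Since $A$ is compact and connected, there is an $n$ such that a holomorphic section of $(\psi|_A)^*T_{Y'}$ with zero $n$-jet at $q_0$ is zero.
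Consider the convergent map
\[ J(\theta,v)=\bigl(\pr(\theta),\ v,\ (\partial_v^\beta\ev(\theta,v))_{|\beta|\leq n}\bigr), \]
and let $\delta$ be its differential at the origin.
A vector in $\ker\delta$ has no $v$-component and is killed by $d\pr$.
It is therefore a Zariski tangent vector to the fiber of $H\to K$, that is, a section of $(\psi|_A)^*T_{Y'}$.
The last components of $\delta$ give the $n$-jet of this section at $q_0$, so the section is zero.
Thus $\delta$ is injective.

By \eqref{eq:section},
\[ J(h(t),v)=\bigl(t,v,(\partial_v^\beta\psi(t,v))_{|\beta|\leq n}\bigr). \]
Write $J=J(0)+\delta+Q$.
The second part of Lemma~\ref{lem:trick} gives \eqref{eq:h}.
Substituting \eqref{eq:h} into $\psi(t,v')=\ev(h(t),v')$ gives \eqref{eq:reflection}.
\end{proof}

\subsection{Chains}

Let $\xi_1,\dots,\xi_m$ be the frames of Section~\ref{ssec:free} near $q_0$, and let $\sigma(b)$ be the point of $U$ with coordinates $(b,0,0)$.
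To a word $I=(i_1,\dots,i_j)$ we attach the holomorphic germ
\[ g_I(b,s)=\exp(s_j\xi_{i_j})\circ\dots\circ\exp(s_1\xi_{i_1})(\sigma(b)), \]
which preserves $b$.

\begin{lemma}
\label{lem:chain-tame}
For every word $I$ and every multi-index $\alpha$, the series $(\partial^\alpha\phi)\circ\mu\circ g_I$ is tame.
\end{lemma}

\begin{proof}
We use induction on the length of $I$, for all $\alpha$ at once.
For the empty word, the series involves only $b$.
Let $I'$ be obtained from $I$ by appending a letter $i$.
If $\xi_i$ is a section of $\ker d\mu$, then $\mu\circ g_{I'}=\mu\circ g_I$ and we are done.

If $\xi_i$ is a section of $\ker dp$, we can write $g_I=(t,v)$ and $g_{I'}=(t,v')$ with the same convergent series $t$.
Apply \eqref{eq:reflection} to $\psi=j^k\phi\circ\mu$, with $Y'=J^k(X,Y)$.
By the chain rule and the induction hypothesis, all series $(\partial_v^\beta\psi)\circ g_I$ are tame.
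Hence $\psi\circ g_{I'}$ is tame.
Its components include $(\partial^\alpha\phi)\circ\mu\circ g_{I'}$ for $|\alpha|\leq k$, and $k$ is arbitrary.
\end{proof}

The maps $g_I$ need not be submersive at the origin, which is the only place where a formal series can be composed with them a priori.
The next lemma gets around this.

\begin{lemma}
\label{lem:loop}
There is a word $I$ for which one can find arbitrarily small vectors $\gamma$ such that $g_I$ is a submersion at $(0,\gamma)$ and $g_I(0,\lambda\gamma)=q_0$ for all $|\lambda|<2$.
\end{lemma}

\begin{proof}
Choose a word $I_0=(i_1,\dots,i_j)$ for which the generic rank $\rho$ of $g_{I_0}(0,\cdot)$ is maximal.
Near a small $s$ where this rank is attained, the image is a submanifold of dimension $\rho$.
Every $\xi_i$ is tangent to it, since otherwise appending $i$ would increase the rank.
So all iterated brackets are tangent to it, and $\rho$ is the dimension of the leaf $\{b=0\}$.
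As $g_{I_0}$ preserves $b$, it is a submersion at $(0,s)$ for all $s$ in a dense subset of a neighborhood of $0$.

For such an $s$, take
\[ I=(i_1,\dots,i_j,i_j,\dots,i_1),\qquad \gamma=(s_1,\dots,s_j,-s_j,\dots,-s_1). \]
At $\lambda\gamma$ the flows cancel in pairs.
When the last $j$ parameters are fixed, $g_I$ is $g_{I_0}$ followed by a local biholomorphism, so $g_I$ is a submersion at $(0,\gamma)$.
\end{proof}

\begin{proposition}
\label{prop:tame}
The Taylor series $\phi(b,z)$ of $\phi$ at $x_0$ is tame.
\end{proposition}

\begin{proof}
Let $I$ be as in Lemma~\ref{lem:loop}.
By Lemma~\ref{lem:chain-tame}, we have $\phi(\mu(g_I(b,s)))=\Psi(\Lambda(b),b,s)$ with $\Psi$ convergent.
Let $\Delta=\{|\lambda|<2\}$, and choose $\gamma$ so small that $\Psi$ and $g_I$ are holomorphic near the disc $\{s=\lambda\gamma,\ \lambda\in\Delta\}$, the other variables being zero.
Substituting $s=\lambda\gamma+s'$ gives
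\begin{equation}
\label{eq:loop}
\phi\bigl(\mu(g_I(b,\lambda\gamma+s'))\bigr)=\Psi(\Lambda(b),b,\lambda\gamma+s')
\end{equation}
in $\CC[[b,s',\lambda]]$.

Both sides belong to the subring $\cO(\Delta)[[b,s']]$.
For the left-hand side, this is because $\mu(g_I(0,\lambda\gamma))=x_0$ for all $\lambda\in\Delta$, so that the argument of $\phi$ lies in the ideal $(b,s')$ of this subring.
For the right-hand side, it is because $\Lambda(0)=0$.
We may therefore set $\lambda=1$ in \eqref{eq:loop}.

The germ $(b,s')\mapsto\mu(g_I(b,\gamma+s'))$ is a submersion onto $(X,x_0)$ preserving $b$.
It has a holomorphic section $(b,z)\mapsto(b,\iota(b,z))$ with $\iota(0,0)=0$.
Composing with this section, we obtain
\[ \phi(b,z)=\Psi\bigl(\Lambda(b),b,\gamma+\iota(b,z)\bigr). \qedhere \]
\end{proof}

\subsection{Approximation}

It remains to replace $\Lambda$ by a convergent series, in such a way that the result extends along the whole of $A$.

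\begin{proof}[Proof of Theorem~\ref{thm:second}]
Let $\psi=\phi\circ\mu$, and let $H$ and $h$ be attached to $\psi$ as in Section~\ref{ssec:reflection}.
By Proposition~\ref{prop:tame}, $\psi$ and its derivatives are tame.
Setting $v=0$ in \eqref{eq:h} shows that $h$ is tame.
So we can write
\[ \phi(x)=G(\Lambda(b),x),\qquad h(t)=\tilde h(\Lambda(b),t), \]
with $G$ and $\tilde h$ convergent.
Let $F_1,\dots,F_l$ generate the ideal of $H$ in $\CC^e$.
Then $\Lambda=\Lambda(b)$ satisfies
\begin{equation}
\label{eq:system}
F_i(\tilde h(\Lambda,t))=0,\qquad
\pr(\tilde h(\Lambda,t))=t,\qquad
\ev(\tilde h(\Lambda,t),v)=G(\Lambda,\mu(t,v)).
\end{equation}
Expanding in powers of $\tau$ and $v$ turns \eqref{eq:system} into a system of convergent equations in $(\Lambda,b)$.
By Theorem~\ref{thm:artin}, it has a convergent solution $\Lambda'(b)$ congruent to $\Lambda(b)$ modulo $(b)^{k+1}$.

By the first two equations, $h'(t)=\tilde h(\Lambda'(b),t)$ is a holomorphic section of $H\to K$ over a smaller ball $K'$.
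It agrees with $h$ to order $k$.
It therefore defines a holomorphic map $\psi':p^{-1}(K')\to Y$ that agrees with $\psi$ to order $k$ along $A$.
By the third equation, $\psi'$ factors through $\mu$ near $q_0$.
So $d\psi'$ vanishes on $\ker d\mu$ near $q_0$, and then everywhere, since $p^{-1}(K')$ is connected.
By Lemma~\ref{lem:flat}, $\psi'=\phi'\circ\mu$ for a holomorphic map $\phi':(X,A)\to Y$ that agrees with $\phi$ to order $k$.
This proves (2).

If $c(0)=0$, there are no variables $b$ and $h$ itself converges.
Then $\phi'$ agrees with $\phi$ to all orders, which proves (1).

Finally, let $\phi$ be an isomorphism onto the formal neighborhood of $A'\subset X'$, and take $Y=X'$ and $k\geq1$.
The map $\phi'$ sends $A$ biholomorphically onto $A'$, and its differential is invertible along $A$.
Hence it is a biholomorphism of germs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
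(1) By Lemma~\ref{lem:defect}, the set where $c$ exceeds its minimum is a proper analytic subset of $K$.
Theorem~\ref{thm:second} applies to $A_t$ for every $t$ outside it.

(2) Let $X$ be the total space of a globally generated bundle $W$ on $A$, so that $N=W$.
The graphs of sections define a map from $H^0(A,W)$ to the Douady space, which is an isomorphism on Zariski tangent spaces at $0$.
Since its source is smooth, it is a local isomorphism, and $A$ is free.
Translation by a section $t$ is an automorphism of $X$ carrying $A$ to $A_t$.
Hence $c$ is constant, and Theorem~\ref{thm:second} applies.

(3) If $H^0(A,N^\vee)=0$, then $c(0)=0$ by Lemma~\ref{lem:defect}.
If $N$ is trivial, then $\dim U=\dim X$, so $\ker d\mu=0$ and $c$ is constant, equal to $\dim K$.
A globally generated line bundle satisfies one of these two conditions.

(4) A rational curve with globally generated normal bundle is free \cite{Kod}.
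If $N$ is ample or trivial, we apply (3).
Otherwise, Theorem~\ref{thm:first} provides a counterexample.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn}
V.~I. Arnold, \emph{Bifurcations of invariant manifolds of differential equations and normal forms of neighborhoods of elliptic curves}, Funct. Anal. Appl. \textbf{10} (1976), 249--259.

\bibitem{Art}
M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem{BER}
M.~S. Baouendi, P.~Ebenfelt, and L.~P. Rothschild, \emph{Rational dependence of smooth and analytic CR mappings on their jets}, Math. Ann. \textbf{315} (1999), 205--249.

\bibitem{BRZ}
M.~S. Baouendi, L.~P. Rothschild, and D.~Zaitsev, \emph{Equivalences of real submanifolds in complex space}, J. Differential Geom. \textbf{59} (2001), 301--351.

\bibitem{BV}
P.~Batakidis and Y.~Voglaire, \emph{Atiyah classes and dg-Lie algebroids for matched pairs}, J. Geom. Phys. \textbf{123} (2018), 156--172.

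\bibitem{CG}
M.~Commichau and H.~Grauert, \emph{Das formale Prinzip f\"ur kompakte komplexe Untermannigfaltigkeiten mit 1-positivem Normalenb\"undel}, Recent developments in several complex variables, Ann. of Math. Stud., vol. 100, Princeton Univ. Press, 1981, pp.~101--126.

\bibitem{Dou}
A.~Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier \textbf{16} (1966), 1--95.

\bibitem{Fed}
B.~V. Fedosov, \emph{A simple geometrical construction of deformation quantization}, J. Differential Geom. \textbf{40} (1994), 213--238.

\bibitem{Gra}
H.~Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. \textbf{146} (1962), 331--368.

\bibitem{Gri}
P.~A. Griffiths, \emph{The extension problem in complex analysis II: embeddings with positive normal bundle}, Amer. J. Math. \textbf{88} (1966), 366--446.

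\bibitem{Hir}
A.~Hirschowitz, \emph{On the convergence of formal equivalence between embeddings}, Ann. of Math. (2) \textbf{113} (1981), 501--514.

\bibitem{HH}
J.~Hong and J.-M. Hwang, \emph{Formal principle with convergence for rational curves of Goursat type}, preprint, 2024.

\bibitem{Hwa}
J.-M. Hwang, \emph{An application of Cartan's equivalence method to Hirschowitz's conjecture on the formal principle}, Ann. of Math. (2) \textbf{189} (2019), 979--1000.

\bibitem{Kod}
K.~Kodaira, \emph{A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds}, Ann. of Math. (2) \textbf{75} (1962), 146--162.

\bibitem{KS}
I.~Kossovskiy and R.~Shafikov, \emph{Divergent CR-equivalences and meromorphic differential equations}, J. Eur. Math. Soc. \textbf{18} (2016), 2785--2819.

\bibitem{Nag}
T.~Nagano, \emph{Linear differential systems with singularities and an application to transitive Lie algebras}, J. Math. Soc. Japan \textbf{18} (1966), 398--404.

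\bibitem{Pou}
G.~Pourcin, \emph{Th\'eor\`eme de Douady au-dessus de $S$}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{23} (1969), 451--459.

\bibitem{Ste}
V.~Steinbiss, \emph{Das formale Prinzip f\"ur reduzierte komplexe R\"aume mit einer schwachen Positivit\"atseigenschaft}, Math. Ann. \textbf{274} (1986), 485--502.

\bibitem{SX}
M.~Sti\'enon and P.~Xu, \emph{Fedosov dg manifolds and Gerstenhaber algebras associated with Lie pairs}, 2016, arXiv:1605.09656.

\end{thebibliography}

\end{document}
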